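\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\e}{\varepsilon}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\mm}{\mathsf m}
\newcommand{\ee}{\mathsf e}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Second order derivatives of convex functions]
{Second order derivatives of convex functions on Carnot groups of arbitrary step}
\author{Claude}
\date{Autonomous unpublished manuscript}

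\begin{document}
\maketitle

\section{Introduction}

The second distributional derivatives of a convex function in $\R^n$ are
measures, and from this one can deduce Aleksandrov's theorem that the function
has a second order expansion almost everywhere. On a Carnot group with
horizontal vector fields $X_1,\dots,X_m$, the corresponding class is that of the
$\cH$--convex functions, introduced in \cite{DGN} and \cite{LMS}. Ambrosio and
Magnani \cite{AM} showed that a function has a second order expansion a.e., in
the $L^1$ sense, if all its derivatives $X_iX_ju$ are measures, that is, if it
belongs to $BV^2_\HH$. They asked whether $\cH$--convex functions have this
property. Convexity gives a sign only to the symmetric part of the matrix
$[X_iX_ju]$, so the question is about the commutators $[X_i,X_j]u$.

Guti\'errez and Montanari \cite{GM} gave a positive answer in the Heisenberg
groups $\HH^n$ by proving that the commutators are in $L^2_{loc}$; see also
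Garofalo and Tournier \cite{GT} for $n=1,2$. The $L^2$ estimate was extended to
all groups of step two by Danielli, Garofalo, Nhieu and Tournier \cite{DGNT}, and
to H\"ormander vector fields of step two by Trudinger \cite{T}. These results rest
on an integration by parts. Beyond step two this produces the additional term
$\sum_{i,j}\int X_iu\,[[X_i,X_j],X_j]u$, which has no sign, see
\cite[Theorem 1.1]{G}. In higher step, both the question of Ambrosio and Magnani
and Aleksandrov's theorem are recorded as open in \cite{MS}, see also \cite{BCK},
and we know of no later solution.

In this paper we answer the question in every Carnot group. We prove that for
each $s$ there is an exponent $p=p(s)>1$ such that every $\cH$--convex function
on a group of step at most $s$ satisfies
\begin{equation}\label{eq:main}
\left(\fint_{B(x_0,r)}|[X_i,X_j]u|^p\,dx\right)^{1/p}
\le \frac{C}{r^2}\,\osc_{B(x_0,7r)}u,
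\end{equation}
see Theorem \ref{thm:osc}. Consequently $u$ is locally in $BV^2_\HH$ and is twice
differentiable a.e., Theorem \ref{thm:differ}. One would like to take $p=2$ in
\eqref{eq:main}, as in step two, or at least to have an exponent independent of
the step. We show in Theorem \ref{thm:examples} that both are impossible. If
$p^*(s)$ denotes the supremum of the $p$ such that $[X_i,X_j]u\in L^p_{loc}$ for
all $\cH$--convex functions on all groups of step at most $s$, then
\begin{equation}\label{eq:pstar}
p^*(2)=2,\qquad 1<p^*(s)<\tfrac{11}{6}\quad\text{for }s\ge3,\qquad
\lim_{s\to\infty}p^*(s)=1 .
\end{equation}
In particular, the $L^2$ estimate already fails in the Engel group. Thus
$L^1_{loc}$ is the best Lebesgue class valid in all Carnot groups at once. We do
not determine the value of $p^*(s)$ for $s\ge3$, and our exponent $p(s)$, which
comes from a compactness argument, is not explicit.

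Let us describe the proof of \eqref{eq:main}. It is enough to work in the free
nilpotent group with two generators $X,Y$, on which $GL_2(\R)$ acts by
automorphisms. Singular integrals give only a weak $L^1$ bound for $[X,Y]u$, and
the loss occurs on the balls of a Calder\'on--Zygmund decomposition, where the
symmetrized Hessian is large. We show that, for a well chosen height of the
decomposition, most of the mass of the Hessian on these balls lies in balls where
its average is nearly of rank one. On such a ball, an automorphism of determinant
one makes the trace of the Hessian much smaller, and it does not change $[X,Y]u$.
This gain allows us to absorb the contribution of the balls.

The mechanism that excludes concentration along a matrix of rank two, Lemma
\ref{lem:rank}, is adapted from the work of De Philippis and Rindler \cite{DR} on
the singular part of measures satisfying a linear PDE. That work was extended to
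Carnot groups by De Philippis, Gervani, Massaccesi and Vittone \cite{DGMV}, with
hypoellipticity in place of ellipticity. Their theorems concern a given measure.
Here we need a statement about averages that is uniform over all convex functions.
Affine renormalization is a familiar source of higher integrability for the
Monge--Amp\`ere equation, see \cite{DFS}. Our examples are built by iterated
perturbations, in the spirit of \cite{CFM}.

Section \ref{sec:prelim} fixes the notation and collects the facts we use about
$BV_\HH$ functions, $\cH$--convexity and singular integrals. The decomposition is
constructed in Section \ref{sec:decomp}, and \eqref{eq:main} is proved in Section
\ref{sec:osc}. Section \ref{sec:aleks} contains the differentiability theorem,
and Section \ref{sec:examples} the examples. An algebraic lemma is proved in the
Appendix.

\section{Preliminaries and $\cH$--convexity}\label{sec:prelim}

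Let $\G$ be a Carnot group of step $s$, with identity $0$ and Lie algebra
$V_1\oplus\dots\oplus V_s$, whose elements we regard as left invariant vector
fields. We fix an orthonormal basis $X_1,\dots,X_m$ of $V_1$. We denote by $d$
the Carnot--Carath\'eodory distance, by $\delta_r$ the dilations and by $Q$ the
homogeneous dimension. Balls are open, $B_r=B(0,r)$, and $cB$ is the ball
concentric with $B$ with $c$ times its radius. Haar measure is invariant under
left and right translations, and we normalize it so that $|B(x,r)|=r^Q$. We write
\[
\nabla u=(X_1u,\dots,X_mu),\qquad
\cH(u)=\left[\frac{X_iX_ju+X_jX_iu}{2}\right],\qquad \Delta u=\trace\cH(u).
\]
For matrices, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator
norm. Note that $|S|\le\trace S$ if $S\ge0$. The function
$q=\frac12(x_1^2+\dots+x_m^2)$, in exponential coordinates, satisfies $\cH(q)=I$
and $[X_i,X_j]q=0$. Our general reference is \cite{FS}.

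\subsection{$BV_\HH$ functions}
A function $u\in L^1(\Omega)$ is in $BV_\HH(\Omega)$ if the distributions $X_ju$
are finite measures. It is in $BV^2_\HH(\Omega)$ if each $X_ju$ is a function in
$BV_\HH(\Omega)$.

\begin{theorem}[Ambrosio and Magnani \cite{AM}, Theorem 3.9]\label{thm:AM}
Let $u\in BV_\HH^2(\Omega)$. For a.e. $x_0\in\Omega$ there is a polynomial $P$ of
homogeneous degree at most two such that
$\fint_{B_r}|u(x_0y)-P(y)|\,dy=o(r^2)$ as $r\to0$.
\end{theorem}

\subsection{$\cH$--convexity}
\begin{definition}
A continuous function $u$ on an open set $\Omega\subset\G$ is $\cH$--convex if,
for all $x\in\G$ and $V\in V_1$, the function $t\mapsto u(x\exp tV)$ is convex on
every interval on which it is defined.
\end{definition}

It would be equivalent to assume measurability instead of continuity \cite{R}.
For smooth $u$ the condition means $\cH(u)\ge0$. It is preserved by locally
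uniform limits. The mollifications $\int\rho_\e(y)u(y^{-1}x)\,dy$ are smooth and
$\cH$--convex, and converge to $u$ locally uniformly. An $\cH$--convex function
is locally Lipschitz for $d$, and for open sets
$\Omega'\Subset\Omega''\Subset\Omega$ we have
\begin{equation}\label{eq:lip}
\|u\|_{L^\infty(\Omega')}+\|\nabla u\|_{L^\infty(\Omega')}
\le C\int_{\Omega''}|u|\,dx,
\end{equation}
with $C$ independent of $u$; see \cite[Theorem 9.2]{DGN} and \cite{JLMS,M}. If $u$
is also smooth, then testing $\Delta u\ge0$ against a cutoff function gives
\begin{equation}\label{eq:mass}
\int_{\Omega'}\Delta u\,dx\le C\osc_{\Omega''}u .
\end{equation}

\subsection{Singular integrals}
By a singular integral we mean an operator $Tf=f*k$, where the distribution $k$
is homogeneous of degree $-Q$ and smooth away from $0$. Such an operator is
bounded in $L^2$ and of weak type $(1,1)$, and its adjoint has the same form
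\cite{F,FS}. By the smoothness of $k$, if $b\in L^1$ vanishes outside a ball $D$
and $\int b=0$, then for all large $\Gamma$
\begin{equation}\label{eq:tail}
\int_{\G\setminus\Gamma D}|Tb|\,dx\le C\,\Gamma^{-1}\|b\|_1 .
\end{equation}
Let $\mathcal R$ be a real, formally self-adjoint, left invariant differential
operator, homogeneous of degree $\nu<Q$. We use two classical facts.
\begin{enumerate}
\item If $\pi(\mathcal R)$ is injective on the smooth vectors of every nontrivial
irreducible unitary representation $\pi$, then $\mathcal R$ is hypoelliptic
(Helffer and Nourrigat \cite{HN}).
\item If $\mathcal R$ is hypoelliptic, then there is a function $\Phi$, smooth
away from $0$ and homogeneous of degree $\nu-Q$, such that
$w=(\mathcal Rw)*\Phi$ for all $w\in C_0^\infty$ (Folland \cite[\S2]{F}).
\end{enumerate}
In particular, if $Q>2$, then $\Delta w\mapsto X_iX_jw$ is given by a singular
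integral.

\subsection{The free group with two generators}
Let $\F=\F_s$ be the free nilpotent group of step $s$ with generators $X=X_1$ and
$Y=X_2$, and put $Z=[X,Y]$. Until Theorem \ref{thm:osc} we work in $\F$ with
$s\ge3$, so that $Q>4$. Constants $C,c$ depend only on $s$ unless we say
otherwise.

For $L\in GL_2(\R)$, let $\alpha_L$ be the automorphism that sends $X_j$ to
$\sum_iL_{ij}X_i$. It maps $B_r$ into $B_{\|L\|r}$. The maps
$\tau=\tau_{x,L}:y\mapsto x\,\alpha_L(y)$ form a group, and each has constant
Jacobian. If we set $u^\tau=|\det L|^{-1}\,u\circ\tau$, then
$(u^\tau)^\sigma=u^{\tau\circ\sigma}$ and
\begin{equation}\label{eq:change}
\cH(u^\tau)=\frac{L^T(\cH(u)\circ\tau)L}{|\det L|},\qquad
|Zu^\tau|=|Zu|\circ\tau .
\end{equation}

Let $\cP$ be the space of smooth functions $a$ on $\F$ with $\cH(a)=0$. It is
invariant under $a\mapsto a^\tau$. Suppose that a distribution $a$ satisfies
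$\cH(a)=0$ in a ball. Then $a$ is smooth, because $\Delta a=0$. By Lemma
\ref{lem:algebra}, all its horizontal derivatives of a fixed order $N$ vanish.
Hence, by Taylor's formula \cite[Chapter 1]{FS}, it is a polynomial of
homogeneous degree less than $N$. So $a$ extends to an element of $\cP$, and
$\cP$ has finite dimension. This is also a special case of the results of
\cite{AL}.

\begin{lemma}\label{lem:poincare}
Let $0<r<R$. If $v$ is smooth and $\cH$--convex in $B_R$, then there is
$a\in\cP$ such that
\[
\sup_{B_r}|v-a|\le C(s,r,R)\int_{B_R}\Delta v\,dx .
\]
\end{lemma}

\begin{proof}
Otherwise there are smooth $\cH$--convex functions $v_k$ with
\[
\sup_{B_r}|v_k|=\inf_{a\in\cP}\sup_{B_r}|v_k-a|=1,\qquad
\int_{B_R}\Delta v_k\,dx\to0 .
\]
Let $U\supset B_r$ be the set of points of $B_R$ having a neighborhood on which
$\{v_k\}$ is bounded in $L^1$. Suppose that $x\in U$, that $V\in\{\pm X,\pm Y\}$,
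and that $x\exp tV\in B_R$ for $0\le t\le t_1$. For a smooth convex function $f$
of one variable and $\beta>0$,
\[
|f(t_1)|\le C(\beta,t_1)\left(\int_{-\beta}^{\beta}|f|\,dt
+\int_{-\beta}^{t_1+\beta}f''\,dt\right).
\]
Take $\beta$ small and $f(t)=v_k(y\exp tV)$, and integrate over $y$ near $x$.
Since $V^2v_k\le\Delta v_k$ and Haar measure is right invariant, we get
$x\exp t_1V\in U$. By Chow's theorem, $U=B_R$. By \eqref{eq:lip}, a subsequence
of $v_k$ then converges locally uniformly in $B_R$ to a function $a$. We have
$\cH(a)=0$, because $|\cH(v_k)|\le\Delta v_k$. So $a\in\cP$, which contradicts
the choice of $v_k$.
\end{proof}

Finally, if $v$ is smooth and $\cH$--convex in $B_3$, then
\begin{equation}\label{eq:weak}
|\{x\in B_2:|Zv(x)|>t\}|\le \frac Ct\,\sup_{B_3}|v|\qquad\text{for }t>0 .
\end{equation}
Indeed, let $\chi\in C_0^\infty(B_3)$ equal $1$ on $B_2$. Then $Z(\chi v)$ is a
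singular integral of $\Delta(\chi v)$, and
$\|\Delta(\chi v)\|_1\le C\sup_{B_3}|v|$ by \eqref{eq:lip} and \eqref{eq:mass}.

\section{A decomposition into degenerate balls}\label{sec:decomp}

The aim of this section is Proposition \ref{pro:decomp}. We first show that the
trace of the Hessian can be recovered from the deviation of the Hessian from a
fixed positive definite direction.

\begin{lemma}\label{lem:T}
Let $S$ be a positive definite symmetric $2\times2$ matrix. There are singular
integrals $T_{ij}$ such that the operator $Tf=\sum_{i,j}T_{ij}f_{ij}$ satisfies
\[
\Delta w=T\big(\cH(w)-S\Delta w\big)\qquad\text{for all }w\in C_0^\infty(\F).
\]
\end{lemma}

\begin{proof}
Let $A_{ij}=\frac12(X_iX_j+X_jX_i)-S_{ij}\Delta$ and
$\mathcal R=\sum_{i,j}A_{ij}^2$. The $A_{ij}$ are formally self-adjoint. So if
$f$ is a smooth vector of a nontrivial irreducible unitary representation $\pi$
and $\pi(\mathcal R)f=0$, then $\pi(A_{ij})f=0$ for all $i,j$.

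Since $\det S\ne0$, the equation $\sum S_{ij}\zeta_i\zeta_j=0$ has two linearly
independent solutions $\zeta\in\C^2$. For each of them, the field
$W=\zeta_1X_1+\zeta_2X_2$ satisfies $W^2=\sum\zeta_i\zeta_jA_{ij}$, and so
$\pi(W)^2f=0$. Lemma \ref{lem:algebra} gives $\pi(X)^Nf=\pi(Y)^Nf=0$. As $\pi(X)$
and $\pi(Y)$ are skew symmetric, $\pi(X)f=\pi(Y)f=0$. Thus $f$ is invariant, and
$f=0$.

Therefore $\mathcal R$ is hypoelliptic, and it has a fundamental solution $\Phi$
homogeneous of degree $4-Q$. We get
$\Delta w=\sum_{i,j}(A_{ij}A_{ij}w)*\Delta\Phi$. Moving one factor $A_{ij}$ onto
the kernel, where it acts as a right invariant operator of degree two, we obtain
kernels homogeneous of degree $-Q$.
\end{proof}

The next lemma says that the Hessian cannot concentrate on small balls if its
averages on them are close to multiples of one positive definite matrix.

\begin{lemma}\label{lem:rank}
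Given $\Lambda\ge1$ and $\e>0$, there is $\eta>0$ with the following property.
Let $v$ be smooth and $\cH$--convex in $B_6$, let
$0\le\varphi\in C_0^\infty(B_4)$, let $S\ge0$ be a symmetric matrix of trace one,
and let $\{D_j\}$ be a countable family of balls in $B_5$. Assume that
\begin{enumerate}
\item[(a)] $\int_{B_6}\Delta v\le\Lambda$, and $\varphi$ and its horizontal
derivatives of order at most three are bounded by $\Lambda$;
\item[(b)] $\sum_j|D_j|\le\eta$ and
$\int_{\F\setminus\bigcup_jD_j}\varphi\,\Delta v\le\eta$;
\item[(c)] $\varphi\,(\cH(v)-S\Delta v)=g+\sum_jb_j$, where $\|g\|_1\le\eta$,
$\sum_j\|b_j\|_1\le\Lambda$, and each $b_j$ vanishes outside $D_j$ and has
integral zero.
\end{enumerate}
Then $\det S\le\e^2$ or $\int\varphi\,\Delta v\,dx\le\e$.
\end{lemma}

\begin{proof}
Suppose that there are counterexamples $v_k,\varphi_k,S_k$ with $\eta=\eta_k\to0$.
Subtracting elements of $\cP$, we may assume by Lemma \ref{lem:poincare} that the
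$v_k$ are uniformly bounded in $B_5$. By \eqref{eq:lip}, after passing to a
subsequence, $v_k$ converges locally uniformly in $B_5$. We may also assume that
$\varphi_k$ converges uniformly together with its horizontal derivatives of order
at most two, and that $S_k\to S$. Then $\det S\ge\e^2$.

If $\chi\in C_0^\infty(B_5)$ is nonnegative and equals $1$ on $B_4$, integration
by parts, (a) and \eqref{eq:lip} give
\[
\int\chi\,|\nabla(v_k-v_l)|^2\,dx\le C(\Lambda)\sup_{\operatorname{supp}\chi}|v_k-v_l| .
\]
Hence $\nabla v_k$ converges in $L^2(B_4)$. Put
$f_k=\varphi_k(\cH(v_k)-S\Delta v_k)$ and apply Lemma \ref{lem:T} to
$w=\varphi_kv_k$. The terms in which a derivative falls on $\varphi_k$ converge in
$L^2$, so
\begin{equation}\label{eq:split}
\varphi_k\Delta v_k=Tf_k+h_k,\qquad\text{where }h_k\text{ converges in }L^2(\F).
\end{equation}

Since $S_k\to S$, the function $f_k$ has a decomposition $g_k+\sum_jb_{k,j}$ as in
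(c), with $\|g_k\|_1\to0$. By the weak type inequality and \eqref{eq:tail}, for
$\beta>0$ and $\Gamma$ large,
\[
|\{|Tf_k|>\beta\}|\le\frac{C_T\|g_k\|_1}{\beta}+\Gamma^Q\eta_k
+\frac{C_T\Lambda}{\Gamma\beta}.
\]
Letting $k\to\infty$ and then $\Gamma\to\infty$, we see that $Tf_k\to0$ in
measure. By (b), also $\varphi_k\Delta v_k\to0$ in measure. Hence the limit of
$h_k$ is zero.

Now multiply \eqref{eq:split} by $\chi$ and integrate:
\[
\int\varphi_k\Delta v_k\,dx=\int\langle f_k,T^*\chi\rangle\,dx+o(1).
\]
The function $T^*\chi$ is smooth, and each $b_{k,j}$ has integral zero and is
supported in a ball of radius at most $\eta_k^{1/Q}$. So the right side tends to
zero. This contradicts $\int\varphi_k\Delta v_k>\e$.
\end{proof}

\begin{proposition}\label{pro:decomp}
For each $0<\e<1$ there is $t^*=t^*(\e,s)$ with the following property. Let $v$ be
smooth and $\cH$--convex in $B_3$ with $|v|\le1$. Then there are
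$t\in[1,t^*]$, countably many balls $B^i=B(x_i,r_i)$ with $3B^i\subset B_2$, and
matrices $L_i$ with $\det L_i=1$ and $\|L_i\|\le\e^{-1/2}$, such that
\begin{gather}
|Zv|\le t\ \text{ in }B_1\setminus\textstyle\bigcup_iB^i,\qquad
\displaystyle\sum_i|B^i|\le C/t,\label{eq:d1}\\
\fint_{3B^i}\Delta v\,dx\le Ct,\qquad \fint_{3B^i}|Zv|^{1/2}dx\le Ct^{1/2},
\label{eq:d2}\\
\sum_i\int_{3B^i}\trace\big(L_i^T\cH(v)L_i\big)\,dx\le C\e .\label{eq:d3}
\end{gather}
The constant $C$ does not depend on $\e$.
\end{proposition}

\begin{proof}
Let $H$, $\lambda$ and $h$ be equal to $\cH(v)$, $\Delta v$ and $|Zv|^{1/2}$ in
$B_2$, and to zero elsewhere. Then $|H|\le\lambda$ and $\int\lambda\le C$. Let $M$
be the uncentered Hardy--Littlewood maximal operator, and consider the bounded
open sets
\[
O(t)=\{M\lambda>t\}\cup\{Mh>t^{1/2}\}.
\]
We have $|\{Mh>\beta\}|\le C\beta^{-1}\int_{\{h>\beta/2\}}h\le C\beta^{-2}$ by
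\eqref{eq:weak}. Hence $|O(t)|\le C/t$.

Take a Whitney covering of $O(t)$ by balls $B^i=B(x_i,r_i)$, with
$r_i=d(x_i,\F\setminus O(t))/100$ and with the balls $\frac15B^i$ disjoint. The
balls $10B^i$ have bounded overlap, and two of them that meet have comparable
radii. Normalizing translated dilates of a bump function, we get functions
$0\le\varphi_i\in C_0^\infty(4B^i)$ with $\sum_i\varphi_i=\mathbf 1_{O(t)}$ and
$\varphi_i\ge c$ on $3B^i$. Their horizontal derivatives of order $l\le3$ are
bounded by $Cr_i^{-l}$. Since $101B^i$ meets the complement of $O(t)$,
\begin{equation}\label{eq:avg}
\fint_B\lambda\le Ct,\qquad\fint_Bh\le Ct^{1/2}
\end{equation}
for every ball $B$ of radius at least $r_i$ that meets $10B^i$. Fix $t_0\ge1$,
depending only on $s$, such that $r_i\le1/20$ whenever $t\ge t_0$.

For any $t\ge t_0$, the balls $B^i$ that meet $B_1$ satisfy $6B^i\subset B_2$,
\eqref{eq:d1} and \eqref{eq:d2}. It remains to choose $t$ and the $L_i$. Let
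$\theta>0$ be small, to be fixed in terms of $\e$. Put $K=\theta^{-2Q}$,
$n=\lceil1/\theta\rceil$, $t_k=t_0K^k$ and $t^*=t_n$.

\smallskip
\emph{Step 1: two consecutive heights.} Let $B^i,\varphi_i$ correspond to
$t=t_k$. Let $\psi_j$ be the partition of unity at the height $Kt$. Let
$D_j=B(y_j,4\rho_j)$ be four times the Whitney ball of $\psi_j$, so that $\psi_j$
is supported in $D_j$.

A point of $O(Kt)\cap5B^i$ lies in a ball on which the average of $\lambda$
exceeds $Kt$ or the average of $h$ exceeds $(Kt)^{1/2}$. For $\theta$ small,
\eqref{eq:avg} shows that this ball has radius less than $r_i$, so it lies in
$7B^i$. The weak type inequality for $M$, applied to $\lambda\mathbf 1_{7B^i}$
and $h\mathbf 1_{7B^i}$, gives
\[
|O(Kt)\cap5B^i|\le CK^{-1/2}|B^i|=C\theta^Q|B^i| .
\]
Let $J_i$ be the set of $j$ such that $D_j$ meets $4B^i$. If
$y\in D_j\cap4B^i$, then $B(y,\min\{\rho_j,r_i\})\subset O(Kt)\cap5B^i$, and so
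$\rho_j\le C\theta r_i$. It follows that, for $\theta$ small,
\begin{equation}\label{eq:nested}
D_j\subset5B^i\ \text{ and }\ \osc_{D_j}\varphi_i\le C\theta\ \text{ for }j\in J_i,
\qquad\sum_{j\in J_i}|D_j|\le C\theta|B^i| .
\end{equation}
In particular, at most $C$ of the $\varphi_i$ are not identically zero on a given
$D_j$.

\smallskip
\emph{Step 2: choice of the height.} Set
\[
\mu_i=\int\varphi_i\lambda,\quad S_i=\frac1{\mu_i}\int\varphi_iH,\qquad
\mu'_j=\int\psi_j\lambda,\quad S'_j=\frac1{\mu'_j}\int\psi_jH,
\]
with the value $I/2$ for the matrix when the mass is zero. These matrices are
nonnegative and have trace one. Define
\[
\mathcal E_k=\sum_i\mu_i|S_i|^2,\qquad
\ell_k=\int_{O(t)\setminus O(Kt)}\lambda,\qquad
\mathcal V_k=\sum_{i,j}|S_j'-S_i|^2\int\varphi_i\psi_j\lambda .
\]
Then $\mathcal E_{k+1}=\sum_j\mu_j'|S_j'|^2$, $0\le\mathcal E_k\le C$ and
$\sum_k\ell_k\le C$. Let $\Theta=\sum_i\varphi_iS_i$. Expanding the square,
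\[
\mathcal V_k\le\mathcal E_{k+1}+\mathcal E_k
-2\sum_j\int\psi_j\langle\Theta,S_j'\rangle\lambda .
\]
By Step 1, the oscillation of $\Theta$ on $D_j$ is at most $C\theta$. Since
$\int\psi_j(S_j'\lambda-H)=0$, we obtain
\[
\sum_j\int\psi_j\langle\Theta,S_j'\rangle\lambda
\ge\int_{O(Kt)}\langle\Theta,H\rangle-C\theta\sum_j\mu_j'
\ge\mathcal E_k-\ell_k-C\theta .
\]
In the last step we used $|\Theta|\le1$ and
$\int_{O(t)}\langle\Theta,H\rangle=\mathcal E_k$. Therefore
\[
\mathcal V_k\le\mathcal E_{k+1}-\mathcal E_k+2\ell_k+C\theta .
\]
Summing over $0\le k<n$, we find an index $k$ with
$\mathcal V_k+\ell_k\le C\theta$. From now on $t=t_k$ for this $k$.

\smallskip
\emph{Step 3: application of Lemma \ref{lem:rank}.} Put
\[
z_i=\int_{\F\setminus O(Kt)}\varphi_i\lambda
+\sum_j|S_j'-S_i|\int\varphi_i\psi_j\lambda .
\]
By the Cauchy--Schwarz inequality,
$\sum_iz_i\le\ell_k+C\mathcal V_k^{1/2}\le C\theta^{1/2}$. Call $i$ exceptional if
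$z_i>\theta^{1/4}t|B^i|$. Since $\mu_i\le Ct|B^i|$,
\begin{equation}\label{eq:exc}
\sum_{i\text{ exceptional}}\mu_i\le C\theta^{1/4}.
\end{equation}

Suppose that $B^i$ meets $B_1$ and $i$ is not exceptional. Write
$\varphi_i(H-S_i\lambda)=g+\sum_{j\in J_i}b_j$, where
\begin{align*}
b_j&=\varphi_i(y_j)\,\psi_j\,(H-S_j'\lambda),\\
g&=\mathbf 1_{\F\setminus O(Kt)}\varphi_i(H-S_i\lambda)
+\sum_{j\in J_i}\varphi_i\psi_j(S_j'-S_i)\lambda\\
&\qquad+\sum_{j\in J_i}(\varphi_i-\varphi_i(y_j))\psi_j(H-S_j'\lambda).
\end{align*}
Each $b_j$ is supported in $D_j$ and has integral zero. By \eqref{eq:avg} and
\eqref{eq:nested},
\[
\sum_{j\in J_i}\|b_j\|_1\le Ct|B^i|,\qquad
\|g\|_1\le2z_i+C\theta t|B^i|\le C\theta^{1/4}t|B^i| .
\]
Also, the integral of $\varphi_i\lambda$ outside $\bigcup_{j\in J_i}D_j$ is at
most $z_i$. Thus the functions $t^{-1}r_i^{-2}v(x_i\delta_{r_i}y)$ and
$\varphi_i(x_i\delta_{r_i}y)$ and the matrix $S_i$ satisfy the hypotheses of Lemma
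\ref{lem:rank}, with $\Lambda=C$ and with $C\theta^{1/4}$ in place of $\eta$. We
now fix $\theta$ so small that the lemma applies and $\theta^{1/4}\le\e$. We
conclude that
\begin{equation}\label{eq:alt}
\det S_i\le\e^2\qquad\text{or}\qquad\mu_i\le\e\,t|B^i| .
\end{equation}

\smallskip
\emph{Step 4: choice of the matrices.} Keep only the balls $B^i$ that meet $B_1$.
If $\det S_i\le\e^2$, then the smaller eigenvalue of $S_i$ is at most $2\e^2$. In
this case let $L_i$ act as $\e^{-1/2}$ on a corresponding eigenvector and as
$\e^{1/2}$ on its orthogonal complement. Then $\trace(L_i^TS_iL_i)\le3\e$. In all
other cases let $L_i=I$. Since $\varphi_i\ge c$ on $3B^i$ and $H\ge0$, the left
side of \eqref{eq:d3} is at most
\[
C\sum_i\mu_i\trace(L_i^TS_iL_i)
\le C\Big(3\e\sum_i\mu_i+\e t\sum_i|B^i|+\theta^{1/4}\Big)\le C\e,
\]
by \eqref{eq:exc} and \eqref{eq:alt}.
\end{proof}

\section{Oscillation estimate}\label{sec:osc}

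We first prove the estimate in the free group.

\begin{proposition}\label{pro:free}
There are $p\in(1,2]$ and $C$, depending only on $s$, such that
\[
\|Zu\|_{L^p(B_1)}\le C\osc_{B_5}u
\]
for every smooth $\cH$--convex function $u$ in $B_5\subset\F_s$.
\end{proposition}

\begin{proof}
Let $1<p\le2$. All the constants below are independent of $p$. For $w$ smooth
near $\overline{B_4}$, put
\[
\mm(w)=\fint_{B_4}\Delta w\,dx,\qquad
\ee(w)=\inf_{a\in\cP}\|Z(w-a)\|_{L^p(B_1)} .
\]
Neither quantity changes when an element of $\cP$ is added to $w$. Since $\cP$ is
a finite dimensional space of polynomials, we have
$\sup_{B_1}|Za|\le C(\int_{B_1}|Za|^{1/2})^2$ for $a\in\cP$. Writing
$Zw=Z(w-a)+Za$, we deduce
\begin{equation}\label{eq:mod}
\|Zw\|_{L^p(B_1)}\le C\,\ee(w)+C\left(\int_{B_1}|Zw|^{1/2}dx\right)^2 .
\end{equation}

Replacing $u$ by $u+\nu q$ and letting $\nu\to0$ at the end, we may assume that
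$\cH(u)\ge\nu I$ with $\nu>0$. Let $\mathcal T$ be the set of maps
$\tau=\tau_{x,L}$ with $\tau(B_4)\subset B_4$, and let
\[
A=\sup_{\tau\in\mathcal T}\frac{\ee(u^\tau)}{\mm(u^\tau)} .
\]
By \eqref{eq:change}, $\ee(u^\tau)\le\sup_{B_4}|Zu|$ and
$\mm(u^\tau)\ge\nu\trace(L^TL)/|\det L|\ge2\nu$. So $A$ is finite. We shall bound
it in terms of $s$ alone.

Fix $\tau\in\mathcal T$. By Lemma \ref{lem:poincare}, there are $a\in\cP$ and
$c_0=c_0(s)>0$ such that $v=c_0(u^\tau-a)/\mm(u^\tau)$ satisfies $|v|\le1$ in
$B_3$. Since $\mathcal T$ is closed under composition and $\cP$ is invariant,
\begin{equation}\label{eq:ind}
\ee(v^\sigma)\le A\,\mm(v^\sigma)\qquad\text{for all }\sigma\in\mathcal T .
\end{equation}
Apply Proposition \ref{pro:decomp} to $v$, with $\e$ to be chosen. Below,
$C_\e\ge1$ denotes constants depending only on $\e$ and $s$. Let
\[
L_i'=\tfrac14\e^{1/2}r_iL_i,\qquad E_i=\alpha_{L_i'}(B_1),\qquad
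E_i^*=\alpha_{L_i'}(B_4).
\]
Since $\|L_i^{-1}\|=\|L_i\|\le\e^{-1/2}$, we have
$B_{\e r_i/4}\subset E_i\subset E_i^*\subset B_{r_i}$.

For $x\in2B^i$, the map $\sigma=\tau_{x,L_i'}$ sends $B_4$ onto
$xE_i^*\subset3B^i$, and so it belongs to $\mathcal T$. By \eqref{eq:change} and
\eqref{eq:d2},
\begin{gather*}
\mm_i(x):=\mm(v^\sigma)=\fint_{xE_i^*}\trace\big(L_i^T\cH(v)L_i\big)\le C_\e t,\\
\left(\int_{B_1}|Zv^\sigma|^{1/2}\right)^2
=\left(\fint_{xE_i}|Zv|^{1/2}\right)^2\le C_\e t .
\end{gather*}
Hence \eqref{eq:mod} and \eqref{eq:ind} give
\[
\fint_{E_i}|Zv(xy)|^p\,dy\le CA^p(C_\e t)^{p-1}\,\mm_i(x)+C_\e t^p .
\]
Integrate this over $x\in2B^i$. For $y\in E_i^*$ we have
$B^i\subset(2B^i)y\subset3B^i$. So Fubini's theorem and right invariance yield
\[
\int_{B^i}|Zv|^p\le CA^p(C_\e t)^{p-1}
\int_{3B^i}\trace\big(L_i^T\cH(v)L_i\big)+C_\e t^p|B^i| .
\]
Summing over $i$, and using \eqref{eq:d1}, \eqref{eq:d3} and $1\le t\le t^*$, we
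get
\[
\ee(v)^p\le\int_{B_1}|Zv|^p\le C\e\,(C_\e t^*)^{p-1}A^p+C_\e(t^*)^2 .
\]
Now $\ee(v)=c_0\,\ee(u^\tau)/\mm(u^\tau)$. Taking the supremum over $\tau$ gives
\[
A^p\le C_1\e\,(C_\e t^*)^{p-1}A^p+C_\e(t^*)^2,
\]
where $C_1\ge1$ depends only on $s$. Choose first $\e=1/(4C_1)$, and then
$p\in(1,2]$ so close to $1$ that $(C_\e t^*)^{p-1}\le2$. Since $A$ is finite, it
follows that $A\le C$.

In particular, $\ee(u)\le C\,\mm(u)\le C\osc_{B_5}u$ by \eqref{eq:mass}. By
\eqref{eq:weak}, applied to $u-u(0)$, we also have
$(\int_{B_1}|Zu|^{1/2})^2\le C\osc_{B_5}u$. The proposition now follows from
\eqref{eq:mod}.
\end{proof}

\begin{theorem}\label{thm:osc}
For every $s$ there is $p=p(s)>1$ with the following property. Let $\G$ be a
Carnot group of step at most $s$, and let $u$ be $\cH$--convex in an open set
$\Omega\subset\G$. Then the distributions $[X_i,X_j]u$ belong to
$L^p_{loc}(\Omega)$, and \eqref{eq:main} holds whenever
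$B(x_0,8r)\subset\Omega$, with $C$ depending only on $s$ and on the homogeneous
dimension of $\G$.
\end{theorem}

\begin{proof}
We may assume that $s\ge3$, $i\ne j$, $x_0=0$ and $r=1$. Let $p$ be the exponent
of Proposition \ref{pro:free}. Since $p>1$, by mollification and weak compactness
in $L^p$ it suffices to treat smooth $u$.

Let $\Pi:\F_s\to\G$ be the homomorphism sending $X$ to $X_i$ and $Y$ to $X_j$. It
does not increase distances, and it maps horizontal lines to horizontal lines.
For $x\in B_2\subset\G$, the function $u_x(y)=u(x\,\Pi(y))$ is $\cH$--convex in
$B_5\subset\F_s$, and $Zu_x(y)=([X_i,X_j]u)(x\,\Pi(y))$. Proposition
\ref{pro:free} gives
\[
\int_{B_1\subset\F_s}\big|([X_i,X_j]u)(x\,\Pi(y))\big|^p\,dy
\le C\Big(\osc_{B_7}u\Big)^p .
\]
Integrate over $x\in B_2$. For each $y\in B_1\subset\F_s$, the right translate
$B_2\,\Pi(y)$ contains the unit ball of $\G$. So \eqref{eq:main} follows from
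Fubini's theorem.
\end{proof}

\section{Aleksandrov-type theorem in Carnot groups}\label{sec:aleks}

We can now answer the question of Ambrosio and Magnani.

\begin{theorem}\label{thm:differ}
Let $\G$ be any Carnot group, and let $u$ be $\cH$--convex in an open set
$\Omega\subset\G$. Then all the distributions $X_iX_ju$ are Radon measures, and
$u\in BV^2_\HH(\Omega')$ for every open $\Omega'\Subset\Omega$. Moreover, for
a.e. $x_0\in\Omega$ there is a polynomial $P$ of homogeneous degree at most two
such that
\[
u(x_0y)=P(y)+o\big(d(0,y)^2\big)\qquad\text{as }y\to0 .
\]
\end{theorem}

\begin{proof}
By mollification, $V^2u$ is a nonnegative distribution for each $V\in V_1$, and
hence a Radon measure. We have
\[
2X_iX_ju=(X_i+X_j)^2u-X_i^2u-X_j^2u+[X_i,X_j]u,
\]
and the last term is locally integrable by Theorem \ref{thm:osc}. As $u$ and
$\nabla u$ are locally bounded, this proves the first two assertions.

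The passage to a pointwise expansion is known, see \cite{M}, and we include the
short argument. Let $x_0$ and $P$ be as in Theorem \ref{thm:AM}. Write
$P=P_1+P_2$, where $P_1$ has homogeneous degree at most one and $P_2$ is
homogeneous of degree two. Since $P_1$ is affine on horizontal lines, the
functions
\[
u_r(y)=r^{-2}\big(u(x_0\delta_ry)-P_1(\delta_ry)\big)
\]
are $\cH$--convex. They converge to $P_2$ in $L^1(B_3)$ as $r\to0$. By
\eqref{eq:lip} they are uniformly bounded and equicontinuous in $B_2$, so they
converge uniformly on $\overline{B_1}$. This is the stated expansion.
\end{proof}

\section{Limits on the exponent}\label{sec:examples}

The Engel group is the group of step three whose Lie algebra has the basis
$X,Y,Z,W$, with $[X,Y]=Z$, $[X,Z]=W$ and the other brackets equal to zero.

\begin{theorem}\label{thm:examples}
In each of the following cases there is an $\cH$--convex function $u$ on $\G$,
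smooth away from $0$, such that $[X_1,X_2]u$ is not in $L^p$ of any neighborhood
of $0$:
\begin{enumerate}
\item[(i)] $\G=\HH^1$ and $p>2$;
\item[(ii)] $\G$ is the Engel group and $p>74/41$;
\item[(iii)] $p>1$ is arbitrary and $\G=\F_s$, with $s$ large enough depending on
$p$.
\end{enumerate}
\end{theorem}

Since $74/41<11/6$, this theorem, Theorem \ref{thm:osc} and the $L^2$ estimate in
step two \cite{DGNT} give \eqref{eq:pstar}.

In this section $\G$ is one of the groups above, $X=X_1$, $Y=X_2$ and $Z=[X,Y]$.
These groups have the following property.
\begin{quote}
For every positive definite symmetric matrix $P$ there is $L\in GL_2(\R)$ with
$L^TPL=I$ such that $X_j\mapsto\sum_iL_{ij}X_i$ extends to an automorphism
$\alpha_L$.
\end{quote}
For $\HH^1=\F_2$ and for $\F_s$, every $L$ extends. For the Engel group, the maps
$X\mapsto aX+bY$, $Y\mapsto cY$ with $ac\ne0$ extend, and they suffice by the
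Gram--Schmidt process. Formula \eqref{eq:change} remains valid for these $L$.
Define
\[
\mathcal N(\psi)=\|(X^2-Y^2)\psi\|_2^2+\|(XY+YX)\psi\|_2^2,\qquad
\kappa(\G)=\inf\frac{\mathcal N(\psi)}{\|\Delta\psi\|_2^2},
\]
where the infimum is over real nonzero $\psi\in C_0^\infty(\G)$.

\begin{proposition}\label{pro:kappa}
If $p>1+\kappa(\G)$, then the conclusion of Theorem \ref{thm:examples} holds.
\end{proposition}

\begin{proof}
For $w\in C_0^\infty(B_1)$ with $I+\cH(w)>0$, put
\[
J(w)=\int_{B_1}\det\big(I+\cH(w)\big)^{p/2}dx .
\]
After a dilation, there is $\psi\in C_0^\infty(B_1)$ with
$(p-1)\|\Delta\psi\|_2^2>\mathcal N(\psi)$. We have $\int\Delta\psi=0$ and
$4\int\det\cH(\psi)=\|\Delta\psi\|_2^2-\mathcal N(\psi)$. So Taylor's formula
gives
\[
J(\beta\psi)=1+\frac{p\beta^2}{8}
\Big((p-1)\|\Delta\psi\|_2^2-\mathcal N(\psi)\Big)+O(\beta^3).
\]
Replacing $\psi$ by a small multiple, we may assume that $I+\cH(\psi)>0$ and
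$J(\psi)=1+\gamma$ with $\gamma>0$. Also $Z\psi\not\equiv0$, since $\psi$ is
nonzero and has compact support.

We claim that there is $c=c(\G,p,\psi)>0$ with the following property. Given $w$
as above and $\nu>0$, there is $w'\in C_0^\infty(B_1)$ with $|w'|\le\nu$ and
$I+\cH(w+w')>0$ such that
\begin{equation}\label{eq:gain}
J(w+w')\ge(1+c)J(w),\qquad\int|Zw'|^p\,dx\ge c\,J(w).
\end{equation}

Let $H=I+\cH(w)$, and let $\omega>0$ be small in terms of $\psi$ and $p$. Up to a
null set, divide $B_1$ into finitely many open sets $U$, on each of which
$(1-\omega)P\le H\le(1+\omega)P$ for a constant matrix $P>0$. Choose $L$ for this
$P$ as above. For all small $\rho$, the set $U$ contains finitely many disjoint
sets $E_l=x_l\,\alpha_{\rho L}(B_1)$ of total measure at least $2^{-Q-1}|U|$. To
see this, take a compact subset of $\alpha_L^{-1}(U)$ carrying half of its
measure, and a maximal family of disjoint balls of radius $\rho$ centered in it.
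Define
\[
w'\big(x_l\,\alpha_{\rho L}(y)\big)=\rho^2\psi(y),\qquad y\in B_1,
\]
and $w'=0$ outside the sets $E_l$. For $\rho$ small, $|w'|\le\nu$. At the point
$x_l\,\alpha_{\rho L}(y)$ we have
\[
L^T\big(H+\cH(w')\big)L=I+\cH(\psi)(y)+O(\omega),\qquad
|Zw'|=(\det P)^{1/2}|Z\psi(y)| .
\]
For $\omega$ small, it follows that $H+\cH(w')>0$ and that
\begin{gather*}
\int_{E_l}\Big(\det\big(H+\cH(w')\big)^{p/2}-(\det H)^{p/2}\Big)
\ge\frac\gamma2\,(\det P)^{p/2}|E_l|,\\
\int_{E_l}|Zw'|^p=\|Z\psi\|_p^p\,(\det P)^{p/2}|E_l| .
\end{gather*}
Also $(\det P)^{p/2}|U|\ge\frac12\int_U(\det H)^{p/2}$. Summing over $l$ and $U$
proves the claim.

Start from $w_0=0$ and apply the claim with $\nu=2^{-n}$, $n=1,2,\dots$ We get
functions $w_n\in C_0^\infty(B_1)$ such that $|w_n|\le1$, $q+w_n$ is
$\cH$--convex, and $\|Z(w_{n+1}-w_n)\|_p\to\infty$. In particular,
$\sup_n\|Zw_n\|_p=\infty$. Take balls $B(x_k,r_k)$ with disjoint closures, not
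containing $0$, such that $x_k\to0$ and $r_k\to0$. Choose $n_k$ with
$r_k^Q\|Zw_{n_k}\|_p^p\ge1$, and set
\[
u(x)=q(x)+\sum_kr_k^2\,w_{n_k}\big(\delta_{1/r_k}(x_k^{-1}x)\big).
\]
The partial sums are $\cH$--convex and converge uniformly, so $u$ is
$\cH$--convex. It is smooth away from $0$, and $\int_{B(x_k,r_k)}|Zu|^p\ge1$ for
every $k$.
\end{proof}

To estimate $\kappa(\G)$ we use a standard transference argument. If $f$ is a
smooth vector of a unitary representation $\pi$ of $\G$, put
\[
\mathcal N_\pi(f)=\|\pi(X^2-Y^2)f\|^2+\|\pi(XY+YX)f\|^2 .
\]

\begin{lemma}\label{lem:transfer}
We have $\kappa(\G)\,\|\pi(\Delta)f\|^2\le\mathcal N_\pi(f)$.
\end{lemma}

\begin{proof}
Let $\chi\in C_0^\infty(\G)$ be real with $\|\chi\|_2=1$, and let
$\Psi_R(x)=\chi(\delta_{1/R}x)\,\pi(x)f$. For every left invariant operator $D$
homogeneous of degree two,
\[
R^{-Q}\int\|D\Psi_R\|^2dx\to\|\pi(D)f\|^2\qquad\text{as }R\to\infty,
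\]
because each derivative falling on the cutoff gives a factor $R^{-1}$. Regard the
space of $\pi$ as a real Hilbert space. Apply the definition of $\kappa(\G)$ to
the coordinates of $\Psi_R$ in an orthonormal basis, add the inequalities, and let
$R\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
(i) The character with $\pi(X)=i$ and $\pi(Y)=0$ gives $\kappa(\HH^1)\le1$.

\smallskip
(ii) The Engel group has a unitary representation on $L^2(\R)$ in which
$\pi(X)=d/dx$ and $\pi(Y)$ is multiplication by $iP$, with $P(x)=2(x^2-1)$.
Schwartz functions are smooth vectors. If $f$ is a real Schwartz function,
integration by parts gives
\begin{align*}
\|\pi(\Delta)f\|^2-\mathcal N_\pi(f)
&=-4\int P^2ff''-\int(2Pf'+P'f)^2\\
&=-\int\big(3(P')^2+2PP''\big)f^2=\int(16-64x^2)f^2 .
\end{align*}
Let $f$ be the multiple of $e^{-2x^2}$ of norm one. The moments of $f^2$ of order
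$2,4,6,8$ are $\frac18,\frac3{64},\frac{15}{512},\frac{105}{4096}$. So the last
integral equals $8$. Moreover $\pi(\Delta)f=-4(x^4-6x^2+2)f$, whence
$\|\pi(\Delta)f\|^2=\frac{10441}{256}<41$. By Lemma \ref{lem:transfer},
$\kappa(\G)\le33/41$.

\smallskip
(iii) We must show that $\kappa(\F_s)\to0$. The model is the height function $f$
on the sphere $S^2$, with $X$ and $Y$ the infinitesimal rotations about the two
horizontal axes. There $X^2f=Y^2f=-f$ and $XYf=YXf=0$. We shall approximate this
model by vector fields that generate a nilpotent Lie algebra.

Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. For $v\in\R^3$, let $\hat v$ be
the matrix of $w\mapsto v\times w$. Put $v_n=e_1$ for $n$ odd and $v_n=e_2$ for
$n$ even, and let $\Pi_n$ be the orthogonal projection onto $v_n^\perp$. On the
torus with coordinates $\theta_1,\dots,\theta_n$ and normalized measure, let
$R_n=\exp(\theta_n\hat v_n)$ and $U_n=R_n\cdots R_1$, with $U_0=I$. Define
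\[
\xi_0=-e_1,\quad\eta_0=-e_2,\qquad
\xi_n=R_n\Pi_n\xi_{n-1},\quad\eta_n=R_n\Pi_n\eta_{n-1},
\]
and the vector fields
\[
\tilde X=\sum_ka_k\partial_{\theta_k},\quad
\tilde Y=\sum_kb_k\partial_{\theta_k},\qquad
a_k=-\xi_{k-1}\cdot v_k,\quad b_k=-\eta_{k-1}\cdot v_k .
\]
These fields are triangular: $a_k$ and $b_k$ depend only on
$\theta_1,\dots,\theta_{k-1}$. Since $\xi_n=a_nv_n+R_n\xi_{n-1}$, and similarly
for $\eta_n$, induction gives
\begin{equation}\label{eq:U}
\tilde XU_n=U_n\hat e_1+\hat\xi_nU_n,\qquad
\tilde YU_n=U_n\hat e_2+\hat\eta_nU_n .
\end{equation}

Suppose that $w\perp v_n$ depends only on $\theta_1,\dots,\theta_{n-1}$. As
$\theta_n$ varies, $R_nw$ runs uniformly over a circle in the plane $v_n^\perp$,
and this plane contains $v_{n+1}$. Therefore
\[
\|\Pi_{n+1}R_nw\|_2^2=\tfrac12\|w\|_2^2,\qquad
\|\Pi_{n+1}R_nw\|_4^4=\tfrac38\|w\|_4^4 .
\]
The second identity shows that $\xi_n,\eta_n\to0$ in $L^4$. For
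$D\in\{\tilde X,\tilde Y\}$ we have
\[
D\xi_n=R_n\big(\Pi_nD\xi_{n-1}+(D\theta_n)\,v_n\times\xi_{n-1}\big),
\]
which is again of the form $R_nw$ with $w$ as above. Since
$|D\theta_{n+1}|\le|\xi_n|+|\eta_n|$, we get
\[
\|D\xi_{n+1}\|_2\le2^{-1/2}\|D\xi_n\|_2+\big\||\xi_n|+|\eta_n|\big\|_4^2 .
\]
Thus $D\xi_n\to0$ in $L^2$, and likewise $D\eta_n\to0$.

Let $f_n=U_ne_3$, a unit vector in $\R^3$. We have
$\hat e_1^2e_3=\hat e_2^2e_3=-e_3$ and
$\hat e_1\hat e_2e_3=\hat e_2\hat e_1e_3=0$. Differentiating \eqref{eq:U} once
more, we find that
\[
\tilde X^2f_n+f_n,\qquad\tilde Y^2f_n+f_n,\qquad
\tilde X\tilde Yf_n,\qquad\tilde Y\tilde Xf_n
\]
all tend to zero in $L^2$. So, given $\e>0$, there is $n$ such that $f=f_n$
satisfies
\begin{equation}\label{eq:small}
\|(\tilde X^2-\tilde Y^2)f\|_2^2+\|(\tilde X\tilde Y+\tilde Y\tilde X)f\|_2^2
<\e\,\|(\tilde X^2+\tilde Y^2)f\|_2^2 .
\end{equation}

Fix this $n$, and regard the fields and $f_n$ as periodic objects on $\R^n$. Let
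$\chi\in C_0^\infty(\R^n)$ be real and nonzero. For $R$ large,
\eqref{eq:small} holds in $L^2(\R^n)$ for $f=\chi(\theta/R)f_n$, as one sees by
dividing by $R^n$ and letting $R\to\infty$. It continues to hold if $a_k$ and
$b_k$ are replaced by polynomials in $\theta_1,\dots,\theta_{k-1}$ that are close
enough to them in $C^1$ on the support of $f$.

After this replacement, give each $\theta_k$ in turn a positive integer weight
larger than the weighted degrees of $a_k$ and $b_k$. Then $\tilde X$ and
$\tilde Y$ lower the weighted degree of polynomials. So they generate a nilpotent
Lie algebra, of some step $s_0$. All its elements are triangular, hence complete
and divergence free. For every $s\ge s_0$ they therefore integrate to a measure
preserving right action of $\F_s$ on $\R^n$. The associated unitary
representation on $L^2(\R^n;\C^3)$ has $\pi(X)=\tilde X$ and $\pi(Y)=\tilde Y$,
and $f$ is a smooth vector. By Lemma \ref{lem:transfer} and \eqref{eq:small},
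$\kappa(\F_s)<\e$ for $s\ge s_0$.

In all three cases the theorem now follows from Proposition \ref{pro:kappa}.
\end{proof}

\section{Appendix}

We prove here the algebraic lemma used in Sections \ref{sec:prelim} and
\ref{sec:decomp}. It is an algebraic counterpart of the theorem of Antonelli and
Le Donne \cite{AL} on horizontally polynomial functions. The proof is the usual
argument for modules on which the generators act locally nilpotently.

\begin{lemma}\label{lem:algebra}
Let $W_1,W_2$ be a basis of the complexified first layer of $\F_s$. There is $N$
such that every product of $N$ horizontal vector fields can be written as
$D_1W_1^2+D_2W_2^2$, where $D_1,D_2$ are left invariant differential operators
with complex coefficients.
\end{lemma}

\begin{proof}
Let $\mathfrak g$ be the complexified Lie algebra and $\mathcal U$ its enveloping
algebra. Consider the left module
$\mathcal M=\mathcal U/(\mathcal UW_1^2+\mathcal UW_2^2)$. It is graded by
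homogeneous degree, so it is enough to show that it has finite dimension.

Let $\mathcal S$ be the set of $V\in\mathfrak g$ that act locally nilpotently on
$\mathcal M$; this means that each element of $\mathcal M$ is annihilated by some
power of $V$. Since $\mathfrak g$ is nilpotent, the derivation
$\operatorname{ad}W_i$ is locally nilpotent on $\mathcal U$. The formula
\[
W_i^nD=\sum_{k=0}^n\binom nk\big((\operatorname{ad}W_i)^kD\big)W_i^{n-k},
\qquad D\in\mathcal U,
\]
then shows that $W_1,W_2\in\mathcal S$. Hence $e^{tW_i}$ is a well defined
invertible operator on $\mathcal M$, and on $\mathcal M$ we have
$e^{tW_i}Ve^{-tW_i}=e^{t\operatorname{ad}W_i}V$ for $V\in\mathfrak g$. It follows
that $\mathcal S$ is invariant under $e^{t\operatorname{ad}W_i}$. So the span of
$\mathcal S$ is invariant under $\operatorname{ad}W_1$ and
$\operatorname{ad}W_2$, and therefore equals $\mathfrak g$.

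Choose a basis $A_1,\dots,A_l$ of $\mathfrak g$ in $\mathcal S$. By the
Poincar\'e--Birkhoff--Witt theorem, $\mathcal M$ is spanned by the classes of the
monomials $A_1^{k_1}\cdots A_l^{k_l}$. Using the local nilpotence of
$A_l,A_{l-1},\dots,A_1$ in turn, we see that only finitely many of these classes
are nonzero.
\end{proof}

\end{document}
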